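\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Et}{\widetilde{\mathbb{E}}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ii}{\mathrm{i}}

\title{Deterministic Volume Computation for Sections of the Cross-Polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the continuous spin model with density proportional to $\exp(-\|Ax\|_1)$, where $A$ is an arbitrary $m\times n$ matrix of rank $n$. Its partition function is $n!$ times the volume of the polytope $\{x:\|Ax\|_1\le1\}$, which is, up to a linear map, an arbitrary central section of the cross-polytope. We give a deterministic algorithm that computes this volume within a factor $1\pm\epsilon$ in time quasi-polynomial in $m/\epsilon$. The matrix may be dense and arbitrarily ill-conditioned, and no form of correlation decay is assumed. The algorithm runs a Langevin chain on every seed of a polylogarithmically-wise independent generator, and we prove that this much independence suffices. The same method handles the unit ball of every subspace of $\ell_\alpha^m$ for $1\le\alpha\le2$, integrals of well-conditioned log-concave products of smooth ridge functions, and Gaussian orthant probabilities with polylogarithmic condition number.
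\end{abstract}

\noindent{\bf Key Words.} Volume computation, convex polytope, partition function, Gibbs measures, deterministic approximation, Langevin dynamics, bounded independence.\\
{\bf Mathematics Subject Classification.} Primary: 68W25, 52B55; Secondary: 60J22, 82B20.

\section{Introduction}

\subsection{Background and Motivation}

Computing the volume of a polytope exactly is \#P-hard \cite{DF}, yet a random walk approximates it to any relative accuracy in polynomial time \cite{DFK}. For convex bodies presented by an oracle, the randomness cannot be removed \cite{BF}. That lower bound says nothing about explicitly given polytopes, and it is a long-standing problem whether these admit a deterministic approximation scheme. The known general polynomial time algorithms lose a factor that is at least exponential in the dimension; see \cite{BaR,NS}.

For discrete models, the standard route to deterministic approximate counting is correlation decay \cite{BG,We}. Gamarnik and Ramanan \cite{GR} brought this point of view to volumes. They regarded the uniform measure on the linear programming relaxation of the independent set polytope as a Gibbs measure, and showed that it has no phase transition on regular trees. Deterministic approximation schemes followed for truncations of this polytope \cite{GS,BeR} and of the fractional matching polytope \cite{GN}. Barvinok \cite{Ba} recently gave quasi-polynomial algorithms for Gaussian and exponential integrals, with applications to volumes, when the exponent is a sum of functions of few coordinates with small Lipschitz constants. In all of these algorithms the interactions are local, and the measure is a weak perturbation of a product measure. Recent work that removes degree bounds for discrete spin systems \cite{YZ} likewise starts from a high temperature condition and extends it by zero-freeness.

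Randomized volume algorithms need none of these hypotheses. They use only convexity. It is therefore natural to ask whether convexity can also drive a deterministic algorithm, for polytopes in which all variables interact and correlations do not decay.

\subsection{Discussion of Results}

We answer this question affirmatively for the polytopes
\[
K(A)=\{x\in\R^n:\|Ax\|_1\le1\}.
\]
Up to linear maps, these are the central sections of the cross-polytope, or equivalently the polars of centered zonotopes. Our main result (Theorem \ref{th:main}) is a deterministic quasi-polynomial approximation scheme for $\vol K(A)$ that is valid for \emph{every} matrix $A$ of full column rank. To our knowledge no such scheme was known, even when $A$ is the incidence matrix of a general graph. We also treat sections of $\ell_\alpha$ balls (Corollary \ref{cor:lp}), a general class of dense log-concave integrals (Theorem \ref{th:ridge}), and Gaussian measures of boxes and orthants (Corollary \ref{cor:box}).

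We do not settle the problem for general polytopes, and our class does not contain the polytope of \cite{GR}. The running times are quasi-polynomial rather than polynomial, and we have not optimized the exponents.

All the results come from one statement about Markov chain Monte Carlo (Theorem \ref{th:fool}). For the potentials that we consider, the mean output of the Langevin chain is almost unchanged when its noise is replaced by noise that matches only polylogarithmically many Gaussian moments. The proof has three steps. First, convexity prevents the chain from amplifying perturbations, and this makes its whole trajectory close, in Gaussian mean square, to a polynomial of low degree in the noise. By itself this says nothing about a finite set of seeds. Second, we show that the polynomial trajectory nearly obeys the recursion of the chain on most seeds. The reason is that the drift is determined by a few bilinear identities, whose residuals are themselves polynomials of low degree. Third, convexity makes the recursion stable, so on most seeds the true trajectory is near the polynomial one.

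The potential $\|Ax\|_1$ is neither smooth nor well-conditioned. We therefore integrate out $x$ and pass to a model with one spin for each row of $A$. Its drift consists of diagonal entries of an orthogonal projection, and all the estimates we need for it are independent of $A$.

The Gaussian mixture formula behind this step, and its convexity in logarithmic coordinates, are taken from Eskenazis, Nayar and Tkocz \cite{ENT} and Nayar and Tkocz \cite{NT}. Replacing the noise of a diffusion by a moment-matching law is the idea of cubature on Wiener space \cite{LV}, where it is analyzed by short-time Taylor expansion. Bounded independence has been analyzed by Fourier and Hermite methods in, for example, \cite{KNW,Ka}. A different derandomization of Markov chains, for discrete models with local samplers, appears in \cite{FGWWY}.

\subsection{Outline of Paper and Common Notation}

Section \ref{sec:model} defines the model and Section \ref{sec:results} states the results. Section \ref{sec:chain} analyzes Langevin chains with limited independence. Theorem \ref{th:main} is proved in Section \ref{sec:cross} and Theorem \ref{th:ridge} in Section \ref{sec:ridge}. Two standard constructions are left to the appendices.

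Estimates are expressed through a parameter $\theta\ge10$. A quantity is \emph{moderate} if its absolute value is at most $\exp(\theta^{O(1)})$. An \emph{accuracy} is a number $\eta\in(0,1]$ whose inverse is moderate. All dimensions are moderate. Every statement is uniform: the exponents in its conclusion depend only on the exponents in its hypotheses. We chain a bounded number of such statements, so the final exponents are constants.

For a vector, matrix or tensor, $|\cdot|$ is the square root of the sum of the squared entries. Functions of one variable act on vectors coordinatewise, except that $e^u$ denotes the diagonal matrix with entries $e^{u_i}$. For a function $Y$ of a standard Gaussian vector we put $\|Y\|=(\E|Y|^2)^{1/2}$. We write $Y_l$ for its Hermite component of degree $l$, and $\Pi_DY=\sum_{l\le D}Y_l$. For $R\ge1$, we fix a smooth $\chi_R:\R\to[0,1]$ that equals $1$ on $[-R,R]$, vanishes outside $[-R-1,R+1]$, and satisfies $|\chi_R^{(j)}|\le(Cj)^{2j}$ for $j\ge1$, with $C$ absolute. The usual construction from $e^{-1/t}$ has these properties.

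\section{A family of continuous spin models}\label{sec:model}

Let $A$ be an $m\times n$ matrix of rank $n$, with rows $a_1,\dots,a_m$.

\begin{defn}
The model associated with $A$ is the probability measure on $\R^n$ with density $e^{-\|Ax\|_1}/Z(A)$, where $Z(A)=\int_{\R^n}e^{-\|Ax\|_1}dx$.
\end{defn}

By homogeneity, $Z(A)=n!\vol K(A)$. Similarly $Z(A)=(m+n)!\vol\mathcal P(A)$, where
\[
\mathcal P(A)=\Big\{(x,t)\in\R^{n+m}:\ -t_i\le a_i\cdot x\le t_i\ \text{ for all } i,\quad \sum_it_i\le1\Big\}
\]
is given by $2m+1$ explicit inequalities. This family is combinatorially rich. Every polytope is affinely equivalent to a section $\{Ax\ge0,\ \sum_ia_i\cdot x=1\}$ of a simplex, and hence to a face of some $\mathcal P(A)$.

For an example from statistical mechanics, take a connected graph with positive edge weights, pin one spin to zero, and let $\|Ax\|_1=\sum_{uv}w_{uv}|x_u-x_v|$. This is the continuous solid-on-solid model. It has no uniform decay of correlations: already on a path, the spins form a random walk.

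We now pass to the model with one spin per row. For $u\in\R^m$ define
\[
F(u)=\frac12\ln\frac{\det(A^Te^{2u}A)}{\det(A^TA)},\qquad
P(u)=e^uA(A^Te^{2u}A)^{-1}A^Te^u .
\]
Thus $P(u)$ is the orthogonal projection onto the column space of $e^uA$. For $z\in\R$ define
\[
h_0(z)=z+e^z,\qquad W_0(z)=h_0(z)+\tfrac12e^{-2h_0(z)}-\ln(1+e^z).
\]

\begin{lemma}\label{lem:mixture}
The function $F$ is convex, $\partial_iF=P_{ii}\in[0,1]$, and $W_0''\ge1/4$. Moreover,
\begin{equation}\label{eq:mixture}
Z(A)=\frac{(2\pi)^{n/2}(2/\pi)^{m/2}}{\sqrt{\det(A^TA)}}\int_{\R^m}\exp\Big(-\sum_iW_0(z_i)-F(h_0(z))\Big)dz.
\end{equation}
\end{lemma}

\begin{proof}
By the Cauchy--Binet formula, $2F$ is the logarithm of a nonnegative combination of exponentials of linear functions. Hence $F$ is convex, and differentiation gives $\partial_iF=P_{ii}$. Next, with $u=h_0(z)$,
\begin{align*}
W_0''&=(1-e^{-2u})e^z+2e^{-2u}(1+e^z)^2-\frac{e^z}{(1+e^z)^2}\\
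&\ge e^z\big(1-(1+e^z)^{-2}\big)+2e^{-2u}.
\end{align*}
The first term is at least $3/4$ for $z\ge0$, and the second is at least $2e^{-2}>1/4$ for $z\le0$.

For a standard Gaussian $g$ one has $e^{-|t|}=\E e^{-t^2/(2g^2)}$, and $u=-\ln|g|$ has density $\sqrt{2/\pi}\exp(-u-e^{-2u}/2)$. Apply this to each $t=a_i\cdot x$, evaluate the Gaussian integral over $x$, and substitute $u_i=h_0(z_i)$. This gives \eqref{eq:mixture}.
\end{proof}

\section{Main Results}\label{sec:results}

An \emph{$\epsilon$-approximation} of $v>0$ is a rational number in $[(1-\epsilon)v,(1+\epsilon)v]$. Throughout, $\epsilon\in(0,1)$.

\begin{theorem}\label{th:main}
There are an absolute constant $C$ and a deterministic algorithm with the following property. Given $\epsilon$ and a rational $m\times n$ matrix $A$ of rank $n$ and bit length $\langle A\rangle$, it computes $\epsilon$-approximations of $Z(A)$, $\vol K(A)$ and $\vol\mathcal P(A)$ in time
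\[
\langle A\rangle^{C}\exp\big((10+\ln(m/\epsilon))^{C}\big).
\]
\end{theorem}

In particular, the solid-on-solid partition function can be approximated in this time on every weighted graph. Since the theorem tolerates quasi-polynomially many rows, it extends by embedding to other norms. The proof of the following corollary is in Appendix \ref{ap:lp}.

\begin{cor}\label{cor:lp}
For each fixed rational $\alpha\in[1,2]$, the volume of $\{x:\|Ax\|_\alpha\le1\}$ can be $\epsilon$-approximated deterministically within the same time bound, with $C$ depending on $\alpha$.
\end{cor}

Our second theorem concerns dense models with smooth interactions of arbitrary sign. The interactions need not be weak.

\begin{theorem}\label{th:ridge}
Fix $c\ge1$. Let $U(z)=\sum_{j=1}^r\psi_j(b_j\cdot z)$ on $\R^m$, where the matrix with rows $b_j$ has operator norm at most $\theta$. Suppose that
\[
\nabla^2U\succeq\theta^{-1}I,\qquad |\psi_j^{(l)}|\le(\theta l)^{cl}\quad\text{for all }j\text{ and all }l\ge2,
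\]
and that $r$, $m$, $1/\epsilon$, $|\psi_j(0)|$ and $|\psi_j'(0)|$ are at most $e^\theta$. Given access to $b_j$, $\psi_j$ and $\psi_j'$ to any requested precision, an $\epsilon$-approximation of $\int e^{-U}$ can be computed deterministically in time $\exp(\theta^{O(1)})$.
\end{theorem}

\begin{cor}\label{cor:box}
Let $Y\sim N(0,\Sigma)$ in $\R^m$, where $\Sigma$ is rational and $I\preceq\Sigma\preceq\kappa I$. Let $H\ge1$, and let $J_1,\dots,J_m$ be intervals of length at least $1/H$ whose finite endpoints are rationals in $[-H,H]$. Then $\pr(Y\in J_1\times\dots\times J_m)$ can be $\epsilon$-approximated deterministically in time $\exp((10+\kappa+\ln(mH/\epsilon))^{O(1)})$ times a polynomial in the input length.
\end{cor}

The error here is relative, although the probability is typically exponentially small. Taking $J_i=[0,\infty)$ gives the solid angle of any simplicial cone of polylogarithmic condition number in quasi-polynomial time.

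\section{Analysis of Langevin Chains with Limited Independence}\label{sec:chain}

Section \ref{ss:reg} bounds the derivatives of the chain with respect to its noise, and deduces polynomial approximations. Section \ref{ss:transfer} shows how to carry such approximations over to a finite set of seeds. Section \ref{ss:fool} combines the two, and Section \ref{ss:alg} describes the resulting algorithm.

\subsection{A Regularity Property}\label{ss:reg}

For a smooth map $G$ between Euclidean spaces and $j\ge1$, let
\[
[G]_j=\sup_x\ \sup_{|v|=1}\big|\nabla^j(v\cdot G)(x)\big|.
\]
We call $G$ \emph{regular} if $[G]_j\le(\theta j)^{cj}$ for all $j\ge1$, with $c=O(1)$. Each term of the Fa\`a di Bruno formula for $\nabla^j(v\cdot G\circ H)$ is a tensor product of operators $w\mapsto\nabla^l(w\cdot H)$, applied to a derivative of $v\cdot G$. Therefore
\begin{equation}\label{eq:chainrule}
[G\circ H]_j\le\sum_\pi[G]_{|\pi|}\prod_{S\in\pi}[H]_{|S|},
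\end{equation}
where $\pi$ runs over the at most $j^j$ partitions of $\{1,\dots,j\}$. Only the derivatives of $G$ on the range of $H$ matter here.

It follows that a composition of two regular maps is regular. So is a sum of two regular maps, a linear map of operator norm $\theta^{O(1)}$, and a map $z\mapsto(\phi_i(z_i))_i$ with regular $\phi_i$. Applying \eqref{eq:chainrule} to $G(x,y)=(x_iy_i)_i$ shows that the coordinatewise product of two regular maps is regular, provided their coordinates are bounded by $\theta^{O(1)}$.

We call $U:\R^m\to\R$ \emph{admissible} if $\nabla U$ is regular, $|\nabla U(0)|$ is moderate, and $\nabla^2U\succeq\mu I$ with $\mu\ge\theta^{-O(1)}$. Put $L=[\nabla U]_1$. The Langevin chain for $U$ is
\begin{equation}\label{eq:chain}
X^0=0,\qquad X^{t+1}=\Psi(X^t)+\sqrt{2\delta}\,g^{t+1},\qquad \Psi(z)=z-\delta\nabla U(z),
\end{equation}
for $0\le t<N$. We always assume that the step $\delta\le1/L$ is an accuracy and that $T=N\delta$ lies in $[1,\theta^{O(1)}]$. By convexity, $\Psi$ is $1$-Lipschitz. We regard $X^t$ as a function of $g=(g^1,\dots,g^N)\in\R^{mN}$. The norm $\|X^t\|$ is moderate, since $|\Psi(z)|\le|z|+\delta|\nabla U(0)|$.

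\begin{lemma}\label{lem:regular}
If $U$ is admissible, then $X^t$ is regular, uniformly in $t\le N$.
\end{lemma}

\begin{proof}
Let $\alpha_j=\max_t[X^t]_j$. Since $X^t$ does not depend on $g^{t+1}$, we have $[X^{t+1}]_1^2\le[X^t]_1^2+2\delta$. Thus $\alpha_1\le\lambda:=\sqrt{2T}$. For $j\ge2$ we use \eqref{eq:chainrule} with $[\Psi]_1\le1$ and $[\Psi]_l=\delta[\nabla U]_l$ for $l\ge2$. Summing over $t$ gives
\[
\alpha_j\le T\sum_{\pi:|\pi|\ge2}[\nabla U]_{|\pi|}\prod_{S\in\pi}\alpha_{|S|}.
\]
Fix $J$ and put $\Lambda=(\theta J)^c$, so that $[\nabla U]_l\le\Lambda^l$ for $l\le J$. Let $x=1/(4T\Lambda^2\lambda)$ and $s_j=\sum_{l=1}^j\alpha_lx^l/l!$. For $2\le j\le J$, the exponential formula gives
\[
s_j\le\lambda x+T\big(e^{\Lambda s_{j-1}}-1-\Lambda s_{j-1}\big).
\]
If $s_{j-1}\le2\lambda x$, then $\Lambda s_{j-1}\le1$, and so $s_j\le\lambda x+4T\Lambda^2\lambda^2x^2=2\lambda x$. By induction $s_J\le2\lambda x\le1$. Hence $\alpha_J\le J!\,x^{-J}\le(\theta J)^{O(J)}$.
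\end{proof}

Regular functions have small Hermite tails, even after multiplication by a polynomial.

\begin{lemma}\label{lem:tail}
Let $Y$ be a regular scalar function, $D=\theta^{O(1)}$, and $\eta$ an accuracy. There is $D'=\theta^{O(1)}$ such that $\sum_{l>D'}\|pY_l\|\le\eta\|p\|$ for every polynomial $p$ of degree at most $D$.
\end{lemma}

\begin{proof}
We may assume that $Y$ is real and that its regularity exponent $c$ is at least $1$. For $l\ge\theta^{8c}$ put $j=\lfloor l^{1/(8c)}\rfloor$. Then $j\le l/2$ and $(\theta j)^c\le l^{1/4}$. The identity $\E|\nabla^jY|^2=\sum_{l\ge j}\frac{l!}{(l-j)!}\|Y_l\|^2$ gives
\[
\|Y_l\|\le l^{j/4}(l/2)^{-j/2}\le e^{-j}.
\]
Gaussian hypercontractivity states that $\|q\|_{L^r}\le(r-1)^{d/2}\|q\|$ for $r\ge2$ and polynomials $q$ of degree at most $d$ \cite[Chapter 5]{Ja}. H\"older's inequality with exponents $2l+2$ and $2+2/l$ therefore yields
\[
\|pY_l\|\le e(2l+1)^{D/2}\|p\|\,\|Y_l\|\le e^2(2l+1)^{D/2}\exp(-l^{1/(8c)})\|p\|.
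\]
The claim follows on summing over $l>D'$, with $D'$ a sufficiently large power of $\theta$.
\end{proof}

\subsection{Transferring Approximations to a Design}\label{ss:transfer}

Given a finite multiset in the noise space, we write $\Et$ for the average over it and $\|Y\|_\sim=(\Et|Y|^2)^{1/2}$.

\begin{defn}
Let $0<\tau\le1$. The multiset is a \emph{$(k,\tau)$-design} if $|\Et[pq]-\E[pq]|\le\tau\|p\|\|q\|$ for all real polynomials $p,q$ of degree at most $k$.
\end{defn}

For such a design and any real or complex polynomial $q$ of degree at most $k$,
\begin{equation}\label{eq:design}
\|q\|_\sim\le\sqrt2\,\|q\|.
\end{equation}
Designs are obtained by summing $2k$-wise independent signs, as we recall in Appendix \ref{ap:design}.

\begin{lemma}\label{lem:design}
If $k=\theta^{O(1)}$ and $\tau$ is an accuracy, then a $(k,\tau)$-design consisting of rational points of moderate norm can be listed deterministically in moderate time.
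\end{lemma}

Suppose that $Y$ is close to a polynomial $p$ under the Gaussian measure. The next lemma finds a single polynomial that is close to $\phi(Y)$ under the Gaussian measure and close to $\phi(p)$ on the design. We call $\phi:\R\to\R$ \emph{tame} if $|\phi^{(j)}(t)|\le M(1+|t|)(\theta(j+1))^{cj}$ for all $j\ge0$, with $M$ moderate and $c=O(1)$.

\begin{lemma}\label{lem:onedim}
Let $\phi$ be tame and supported in $[-R,R]$, with $R$ moderate. Let $Y$ be real and regular, with $\|Y\|$ moderate, and let $\eta$ be an accuracy. For every sufficiently large $D=\theta^{O(1)}$, there are $k=\theta^{O(1)}$ and a real polynomial $q$ of degree at most $k$ such that, on every $(k,1)$-design,
\[
\|\phi(Y)-q\|+\|\phi(\Pi_DY)-q\|_\sim\le\eta .
\]
\end{lemma}

\begin{proof}
Write $\phi(t)=\int\hat\phi(\xi)e^{\ii\xi t}d\xi$. Integration by parts gives $|\hat\phi(\xi)|\le M'(\theta(j+1))^{cj}|\xi|^{-j}$ for every $j\ge0$, with $M'$ moderate. Hence $M''=1+\int(1+|\xi|)|\hat\phi|$ is moderate, and $\int_{|\xi|>\Xi}|\hat\phi|\le\eta/4$ for some $\Xi=\theta^{O(1)}$. Put $\eta'=\eta/(20M'')$. By Lemma \ref{lem:tail}, the polynomial $p=\Pi_DY$ satisfies $\|Y-p\|\le\eta'$ once $D$ is large enough.

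The functions $V^\xi=e^{\ii\xi Y}$ are regular, uniformly in $|\xi|\le\Xi$. Using Lemma \ref{lem:tail} again, choose $D'$ so that
\[
\sum_{l>D'}\big(\|V^\xi_l\|+\|pV^\xi_l\|\big)\le\eta'.
\]
Let $\Pi=\Pi_{D+D'}$ and $q_\xi=\Pi V^\xi$. Then $q_0=1$, and $q_\xi$ nearly solves the differential equation of $e^{\ii\xi p}$. Indeed, the residual is the polynomial
\[
\rho_\xi:=\partial_\xi q_\xi-\ii pq_\xi=\ii\,\Pi\big((Y-p)V^\xi\big)+\ii\big(\Pi(pV^\xi)-p\,\Pi V^\xi\big).
\]
The first term has norm at most $\eta'$, because $|V^\xi|=1$. In the second term, the components of $V^\xi$ of degree at most $D'$ cancel. Thus $\|\rho_\xi\|\le3\eta'$, and \eqref{eq:design} gives $\|\rho_\xi\|_\sim\le5\eta'$ for $k=2D+D'$. At every point of the noise space,
\[
q_\xi-e^{\ii\xi p}=\int_0^\xi e^{\ii(\xi-s)p}\rho_s\,ds .
\]
Since $p$ is real, $\|q_\xi-e^{\ii\xi p}\|_\sim\le5|\xi|\eta'$. Now take $q=\operatorname{Re}\int_{|\xi|\le\Xi}\hat\phi(\xi)q_\xi\,d\xi$. The two errors in the statement are at most $\eta/4+M''\eta'$ and $\eta/4+5M''\eta'$, respectively.
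\end{proof}

We give a name to the property of the drift that we shall need.

\begin{defn}\label{def:transfer}
Let $X$ be a regular $\R^m$-valued function of the noise, with $\|X\|$ moderate. A function $G:\R^m\to\R$ is \emph{transferable along $X$} if the following holds. For every accuracy $\eta$ and every sufficiently large $D=\theta^{O(1)}$, there are $k=\theta^{O(1)}$ and a polynomial $q$ of degree at most $k$ such that, on every $(k,1)$-design,
\[
\|G(X)-q\|+\Et\,|G(\Pi_DX)-q|\le\eta.
\]
\end{defn}

A linear combination of moderately many uniformly transferable functions, with moderate coefficients, is transferable.

\begin{cor}\label{cor:ridge}
If $\phi$ is tame and $|b|\le\theta^{O(1)}$, then $z\mapsto\phi(b\cdot z)$ is transferable along every $X$ as in Definition \ref{def:transfer}.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:onedim} to $\phi\chi_R$ and $Y=b\cdot X$. The discarded part satisfies $|\phi(t)(1-\chi_R(t))|\le2Mt^2/R$, so it contributes at most $2M(\|Y^2\|+2\|Y\|^2)/R$ to the error. Since $Y$ is $\theta^{O(1)}$-Lipschitz, $\|Y^2\|$ is moderate by Gaussian concentration. A moderate $R$ therefore suffices.
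\end{proof}

\subsection{Limited Independence Suffices}\label{ss:fool}

\begin{theorem}\label{th:fool}
Let $U$ be admissible, and let $f:\R^m\to\R$ have moderate Lipschitz constant and moderate value at $0$. Suppose that $f$ and $\partial_1U,\dots,\partial_mU$ are uniformly transferable along $X^0,\dots,X^N$. Then for every accuracy $\eta$ there are $k=\theta^{O(1)}$ and an accuracy $\tau$ such that, on every $(k,\tau)$-design,
\[
\big|\Et f(X^N)-\E f(X^N)\big|\le\eta .
\]
\end{theorem}

\begin{proof}
Let $\eta'$ be an accuracy, to be fixed at the end. Choose $D\ge1$ large enough for Definition \ref{def:transfer} to apply, with accuracy $\eta'$, to all the given functions at all times. By Lemma \ref{lem:regular}, each $\partial_iU(X^t)$ is regular. By Lemma \ref{lem:tail}, we may therefore also require
\[
\|\partial_iU(X^t)-\Pi_D[\partial_iU(X^t)]\|\le\eta'.
\]
Take $k\ge D$ to be at least all the orders supplied by Definition \ref{def:transfer}.

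Put $p^t=\Pi_DX^t$. Applying $\Pi_D$ to \eqref{eq:chain} gives an identity between polynomials. It therefore holds at every point of the design, and we write it as
\[
p^{t+1}=\Psi(p^t)+\sqrt{2\delta}\,g^{t+1}+\delta\rho^t,\qquad
\rho^t=\nabla U(p^t)-\Pi_D[\nabla U(X^t)].
\]
Let $q$ be the polynomial associated with $\partial_iU$ and $X^t$. By \eqref{eq:design},
\[
\Et|\rho^t_i|\le\Et|\partial_iU(p^t)-q|+\sqrt2\,\big\|q-\Pi_D[\partial_iU(X^t)]\big\|\le4\eta'.
\]
Since $\Psi$ is $1$-Lipschitz, we have $|X^N-p^N|\le\delta\sum_t|\rho^t|$ at every point. Hence $\Et|X^N-p^N|\le4mT\eta'$.

Finally, let $q$ be the polynomial associated with $f$ and $X^N$. We pass from $\Et f(X^N)$ to $\Et f(p^N)$, then to $\Et q$, to $\E q$, and to $\E f(X^N)$. The total error is at most
\[
4mT\eta'\operatorname{Lip}(f)+\eta'+\tau(\|f(X^N)\|+1).
\]
This is at most $\eta$ for suitable accuracies $\eta'$ and $\tau$.
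\end{proof}

\subsection{From Expectations to Partition Functions}\label{ss:alg}

Let $\nu$ be the probability measure with density proportional to $e^{-U}$, where $\mu I\preceq\nabla^2U\preceq LI$. For Gaussian noise and $\delta\le1/L$, the quadratic Wasserstein distance $d_2$ satisfies \cite[Theorem 1]{DK}
\begin{equation}\label{eq:mixing}
d_2(\operatorname{Law}X^N,\nu)\le e^{-\mu T}(\E_\nu|z|^2)^{1/2}+2(L/\mu)\sqrt{\delta m}.
\end{equation}
If $U$ is admissible, the mode of $\nu$ has norm at most $|\nabla U(0)|/\mu$. By strong log-concavity, each fixed moment of $|z|$ under $\nu$ is then moderate.

\begin{prop}\label{prop:alg}
Let $U_\beta$, $\beta\in[0,1]$, be a smooth family of uniformly admissible potentials, with Gibbs measures $\nu_\beta$. Assume the following.
\begin{enumerate}
\item We have $|\partial_\beta U_\beta|+|\partial_\beta^2U_\beta|\le M(1+|z|^2)$ with $M$ moderate.
\item For every accuracy $\eta$ there are functions $f_\beta$, with moderate Lipschitz constants and values at $0$, such that $|\E_{\nu_\beta}(f_\beta-\partial_\beta U_\beta)|\le\eta$.
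\item The functions $f_\beta$ and $\partial_iU_\beta$ are uniformly transferable along the chain for $U_\beta$, whenever its step is below some fixed accuracy.
\end{enumerate}
Then $\ln\big(\int e^{-U_1}/\int e^{-U_0}\big)$ can be computed deterministically, to within any accuracy, in moderate time. The algorithm evaluates $f_\beta$ and $\nabla U_\beta$ moderately many times, each time to within an accuracy and at a point of moderate norm.
\end{prop}

\begin{proof}
The function $\Phi(\beta)=\ln\int e^{-U_\beta}$ satisfies
\[
\Phi'=-\E_{\nu_\beta}\partial_\beta U_\beta,\qquad
\Phi''=\operatorname{Var}_{\nu_\beta}(\partial_\beta U_\beta)-\E_{\nu_\beta}\partial_\beta^2U_\beta .
\]
Thus $\Phi''$ is moderate, and a Riemann sum reduces the task to estimating $\E_{\nu_\beta}f_\beta$ for moderately many $\beta$. By \eqref{eq:mixing}, this mean is within any given accuracy of $\E f_\beta(X^N)$ for suitable $T=\theta^{O(1)}$ and a suitable accuracy $\delta$. By Theorem \ref{th:fool}, we may replace $\E$ by the average over the design of Lemma \ref{lem:design}. The algorithm runs \eqref{eq:chain} at every point of this design. The iterates have moderate norm, and since $\Psi$ is $1$-Lipschitz, rounding errors at most add up over the $N$ steps.
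\end{proof}

\section{Sections of the Cross-Polytope}\label{sec:cross}

In this section $\theta=10+\lceil\ln(m/\epsilon)\rceil$. We apply Proposition \ref{prop:alg} to the integral in \eqref{eq:mixture}. No estimate below depends on $A$.

\subsection{An Admissible Potential}

The derivatives of $h_0$ and $W_0$ are unbounded, so we first alter these functions in their tails. Let $\ell=1+\ln(2\theta)$. Define $h$ and $W$ to agree with $h_0$ and $W_0$ on $[-\ell,\ell]$ and to satisfy
\[
h''=\chi_\ell h_0'',\qquad W''=\chi_\ell W_0''+(1-\chi_\ell)/4 .
\]
Then $h$ is convex, $1\le h'\le1+e^{\ell+1}$, and $W''\ge1/4$. On the rectangle $|\operatorname{Re}z|\le\ell+2$, $|\operatorname{Im}z|\le1$, we have $\operatorname{Re}e^z>0$. Hence $h_0''$ and $W_0''$ are holomorphic and bounded by $\theta^{O(1)}$ there. Cauchy's estimates show that $h$, $h'$ and $W'$ are regular and tame. Define
\[
U_\beta(z)=\sum_iW(z_i)+F(\beta h(z)),\qquad 0\le\beta\le1.
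\]
Since $F$ is convex and nondecreasing in each coordinate, $\nabla^2U_\beta\succeq I/4$. Also,
\begin{equation}\label{eq:grad}
\partial_iU_\beta=W'(z_i)+\beta h'(z_i)P_{ii}(\beta h(z)),\qquad
\partial_\beta U_\beta=\sum_ih(z_i)P_{ii}(\beta h(z)).
\end{equation}

\begin{lemma}\label{lem:modify}
The ratio of $\int e^{-U_1}$ to the integral in \eqref{eq:mixture} lies between $1-2me^{-\theta}$ and $(1-2me^{-\theta})^{-1}$.
\end{lemma}

\begin{proof}
The two integrands agree on $[-\ell,\ell]^m$. Take either potential, and fix all coordinates but $z_i=t$. The result is a convex function $V(t)$. For $|t|\le\ell$, there is $\sigma\in[0,1]$ such that
\[
V'(t)=(1+\sigma-e^{-2h_0(t)})(1+e^t)-\frac{e^t}{1+e^t}.
\]
At $t=\ell-1$ we have $e^t=2\theta$, which gives $V'\ge\theta$. At $t=1-\ell$ we have $e^{-2h_0(t)}\ge3\theta^2$, which gives $V'\le-\theta$. By convexity, $V(t+1)\ge V(t)+\theta$ for $t\ge\ell-1$, and $V(t-1)\ge V(t)+\theta$ for $t\le1-\ell$. So the conditional probability of $|z_i|>\ell$ is at most $2e^{-\theta}$. Each integral therefore has at most a fraction $2me^{-\theta}$ of its mass outside the cube.
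\end{proof}

\begin{lemma}\label{lem:proj}
As a map from $\R^m$ to $\R^{m\times m}$, $P$ satisfies $[P]_j\le2^jj!$.
\end{lemma}

\begin{proof}
Let $E_i$ be the projection onto the $i$th coordinate. Direct differentiation gives
\[
\partial_iP=(I-P)E_iP+PE_i(I-P).
\]
By induction, $\nabla^jP$ is a signed sum of $2^jj!$ tensors. Up to a permutation of its indices, each has the form $Q_0E_{i_1}Q_1\cdots E_{i_j}Q_j$ with $Q_l\in\{P,I-P\}$. Pair such a tensor with a matrix $V$, and sum the squares over $i_1,\dots,i_j$. The result is
\[
\sum_{a,b}(Q_jV^TQ_0)_{ba}^2\,(S_1\cdots S_{j-1})_{ab},
\]
where $S_l$ is the entrywise square of $Q_l$. The row sums of $S_l$ are the diagonal entries of $Q_l$, so they are at most $1$. Hence every entry of $S_1\cdots S_{j-1}$ is at most $1$, and the sum is at most $|V|^2$.
\end{proof}

By \eqref{eq:grad}, Lemma \ref{lem:proj} and the closure properties of Section \ref{ss:reg}, the potentials $U_\beta$ are uniformly admissible. We also need a bound on the individual coordinates of the chain.

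\begin{lemma}\label{lem:mean}
If $\delta\le1/\sup W''$, then the chain for $U_\beta$ satisfies $|\E X^t_i|\le\theta^{O(1)}$ for all $i$ and $t$.
\end{lemma}

\begin{proof}
Let $y^t$ be the one-dimensional chain for $W$, driven by $g^t_i$. The map $y\mapsto y-\delta W'(y)$ is $1$-Lipschitz, and it fixes the minimizer $y_*$ of $W$, which satisfies $|y_*|\le4|W'(0)|=O(1)$. Hence $\E(y^t-y_*)^2\le y_*^2+2T$. Since $0\le P_{ii}\le1$, \eqref{eq:grad} gives $|X^t_i-y^t|\le T\sup h'$.
\end{proof}

\subsection{Transferring the Projection}

Let $P_0=P(0)$. The range of $P(u)$ is that of $e^uP_0$, and the range of $I-P(u)$ is that of $e^{-u}(I-P_0)$. Therefore
\begin{equation}\label{eq:witness}
(I-P(u))\,e^uP_0=0,\qquad P(u)\,e^{-u}(I-P_0)=0.
\end{equation}
These equations determine $P=P(u)$ in a stable way. Indeed, $P=e^uP_0e^{-u}P$ and $I-P=e^{-u}(I-P_0)e^u(I-P)$. For any matrix $Q$ we have $Q-P=Q(I-P)-(I-Q)P$, and so
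\begin{equation}\label{eq:stable}
|Q-P(u)|\le e^{\max_i|u_i|}\Big(\big|(I-Q)e^uP_0\big|+\big|Qe^{-u}(I-P_0)\big|\Big).
\end{equation}

\begin{prop}\label{prop:leverage}
Let $X$ be regular, with $\max_i|\E X_i|\le\theta^{O(1)}$. If $\phi$ is tame, then $G(z)=\phi(z_j)P_{jj}(\beta h(z))$ is transferable along $X$, uniformly in $j$ and $\beta\in[0,1]$.
\end{prop}

\begin{proof}
Fix an accuracy $\eta$. The argument has three steps.

\smallskip\noindent\emph{Step 1. Choice of a window.}
Let $M_0\ge2$ be a moderate number that exceeds $m$, $(\E|X|^4)^{1/4}$ and the moderate constant in the tameness bound for $\phi$. For $B\ge1$ put
\[
M=M_0\exp\Big(\max_{|t|\le B+2}|h(t)|\Big),\qquad\zeta=(\eta/M)^{c_0},
\]
where $c_0$ is a large absolute constant. Then $M\ge B$ and $\ln(1/\zeta)\le\theta^{O(1)}B$. Each $X_i$ is $\theta^{O(1)}$-Lipschitz. So, for $B\ge2\max_i|\E X_i|$, Gaussian concentration bounds $\pr(\max_i|X_i|>B)$ by $2m\exp(-B^2/\theta^{O(1)})$. We can therefore fix $B=\theta^{O(1)}$ such that
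\begin{equation}\label{eq:window}
\pr\big(\max_i|X_i|>B\big)\le\zeta^4.
\end{equation}
Now $M$ is moderate and $\zeta$ is an accuracy. Below, $a\lesssim b$ means $a\le M^{c_1}b$ for an absolute constant $c_1$ that does not depend on $c_0$. It suffices to find a polynomial for which both errors in Definition \ref{def:transfer} are $\lesssim\zeta$.

\smallskip\noindent\emph{Step 2. Estimates under the Gaussian measure.}
Put $u=\beta h(X)$ and $p=\Pi_DX$, with $D$ sufficiently large. Apply Lemma \ref{lem:onedim}, with accuracy $\zeta$, to each $X_i$ and the four tame functions
\[
\chi_B,\qquad\phi\chi_{B+1},\qquad e^{\beta h}\chi_{B+1},\qquad e^{-\beta h}\chi_{B+1}.
\]
Denote the resulting polynomials by $r_i,s_i,d^+_i,d^-_i$, and let $d^\pm$ be the diagonal matrices with entries $d^\pm_i$. These polynomials have norms $\lesssim1$ and degrees $\theta^{O(1)}$.

The entries of $P(u)$ are regular by Lemma \ref{lem:proj}. So Lemma \ref{lem:tail} gives $D'=\theta^{O(1)}$ such that $Q=\Pi_{D'}[P(u)]$ satisfies
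\[
\|(P(u)-Q)d^\pm\|+\|(P(u)-Q)s_j\|\lesssim\zeta.
\]
Define the polynomials
\[
R_+=(I-Q)d^+P_0,\qquad R_-=Qd^-(I-P_0),\qquad q=s_jQ_{jj}.
\]
Let $\chi$ be the diagonal matrix with entries $\chi_{B+1}(X_i)$. Then
\[
R_+=(P(u)-Q)d^+P_0+(I-P(u))(d^+-e^u\chi)P_0+(I-P(u))e^u\chi P_0 .
\]
The first two terms have norm $\lesssim\zeta$. The third is $\lesssim1$ pointwise, and by \eqref{eq:witness} it vanishes off the event in \eqref{eq:window}. The same decomposition applies to $R_-$. For $q-G(X)$ it gives a third term bounded by $|\phi(X_j)|$ on that event, which is controlled by \eqref{eq:window} and H\"older's inequality. Hence
\begin{equation}\label{eq:residuals}
\|R_+\|+\|R_-\|+\|q-G(X)\|+\max_i\|r_i-1\|\lesssim\zeta .
\end{equation}

\smallskip\noindent\emph{Step 3. Estimates on the design.}
Let $k=\theta^{O(1)}$ exceed all the degrees and design orders in Step 2. By \eqref{eq:design} and \eqref{eq:residuals}, we have $\|R_\pm\|_\sim\lesssim\zeta$ and $\|1-\chi_B(p_i)\|_\sim\lesssim\zeta$. Let $\mathcal G$ be the set of design points at which $\max_i|p_i|\le B+1$. Outside $\mathcal G$, some $\chi_B(p_i)$ vanishes, so $\|\mathbb I_{\mathcal G^c}\|_\sim\lesssim\zeta$. Also, $\|G(p)\|_\sim$, $\|q\|_\sim$ and $\|Q\|_\sim$ are $\lesssim1$, by \eqref{eq:design} and the linear growth of $\phi$. The Cauchy--Schwarz inequality gives
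\[
\Et\big[|G(p)-q|\,\mathbb I_{\mathcal G^c}\big]\lesssim\zeta .
\]
On $\mathcal G$, put $\tilde u=\beta h(p)$. There $\chi_{B+1}(p_i)=1$, and \eqref{eq:stable} gives
\[
|Q-P(\tilde u)|\le M\Big(|R_+|+|R_-|+(1+|Q|)\big(|d^+-e^{\tilde u}|+|d^--e^{-\tilde u}|\big)\Big).
\]
By the choice of $d^\pm$, we have $\|(d^\pm-e^{\pm\tilde u})\mathbb I_{\mathcal G}\|_\sim\lesssim\zeta$. Hence $\Et[|Q-P(\tilde u)|\,\mathbb I_{\mathcal G}]\lesssim\zeta$. Finally,
\[
G(p)-q=\phi(p_j)\big(P_{jj}(\tilde u)-Q_{jj}\big)+\big(\phi(p_j)-s_j\big)Q_{jj}.
\]
Here $|\phi(p_j)|\lesssim1$ on $\mathcal G$, and $\|(\phi(p_j)-s_j)\mathbb I_{\mathcal G}\|_\sim\le\zeta$. Thus $\Et[|G(p)-q|\,\mathbb I_{\mathcal G}]\lesssim\zeta$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

\begin{proof}
We verify the hypotheses of Proposition \ref{prop:alg} for the admissible family $U_\beta$. The first follows from \eqref{eq:grad} and from $|\partial^2_\beta U_\beta|\le2|h(z)|^2$, which is a consequence of Lemma \ref{lem:proj}. For the second, take
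\[
f_\beta(z)=\sum_i(h\chi_R)(z_i)\,P_{ii}(\beta h(z)).
\]
Then $|f_\beta-\partial_\beta U_\beta|\le\theta^{O(1)}|z|^2/R$, so a moderate $R$ suffices, and the Lipschitz constant of $f_\beta$ is moderate. The third hypothesis follows from \eqref{eq:grad}, Corollary \ref{cor:ridge} and Proposition \ref{prop:leverage}. The latter applies to each $X^t$ by Lemmas \ref{lem:regular} and \ref{lem:mean}.

It remains to carry out the evaluations. The functions $h$, $h'$, $W$ and $W'$ are computed to any accuracy by one-dimensional quadrature, in moderate time. To evaluate $P(u)$ with $|u|$ moderate, round each $e^{u_i}$ to a rational number with small relative error and moderate bit length. Then compute the projection exactly, by rational linear algebra. This takes time $\langle A\rangle^{O(1)}\exp(\theta^{O(1)})$, and the rounding error is controlled by $[P]_1\le2$.

Since $F(0)=0$, we have $\int e^{-U_0}=(\int_\R e^{-W})^m$, which is again computed by quadrature. Proposition \ref{prop:alg} therefore gives an $\epsilon/4$-approximation of $\int e^{-U_1}$. Now $2me^{-\theta}\le2e^{-10}\epsilon$. Lemmas \ref{lem:modify} and \ref{lem:mixture} thus yield an $\epsilon$-approximation of $Z(A)$, and hence of both volumes.
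\end{proof}

\section{Ridge Potentials and Gaussian Boxes}\label{sec:ridge}

\begin{proof}[Proof of Theorem \ref{th:ridge}]
Let $\Gamma$ be the matrix with rows $b_j$. The map $\nabla U(z)=\Gamma^T(\psi_j'(b_j\cdot z))_j$ is a composition of three regular maps. Hence the potentials $U_\beta=(1-\beta)|z|^2/2+\beta U$ are uniformly admissible. Their partial derivatives are linear combinations of tame ridge functions, so they are transferable by Corollary \ref{cor:ridge}.

The derivative $\partial_\beta U_\beta=U-|z|^2/2$ is a sum of ridge functions $\psi(b\cdot z)$ of at most quadratic growth. Define $f_\beta$ by replacing each $\psi$ with $\psi\chi_R$. For moderate $R$, this function is transferable and has a moderate Lipschitz constant. Moreover, $|f_\beta-\partial_\beta U_\beta|\le M|z|^3/R$, where $M$ is moderate and does not depend on $R$. Thus Proposition \ref{prop:alg} applies. Since $\int e^{-U_0}=(2\pi)^{m/2}$, the theorem follows.
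\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:box}]
Write $Y=\Gamma z+\xi$, where $\Gamma=(\Sigma-I)^{1/2}$ has rows $b_j$, and $z,\xi$ are independent standard Gaussian vectors. The probability in question equals $(2\pi)^{-m/2}\int e^{-U}$, with
\[
U(z)=\frac{|z|^2}2+\sum_j\psi_j(b_j\cdot z),\qquad\psi_j(t)=-\ln\pr(t+\xi_1\in J_j).
\]
By Pr\'ekopa's theorem, $\psi_j$ is convex. Consider the law $N(t,1)$ conditioned on $J_j$. Its variance is $1-\psi_j''(t)\le1$, and for $l\ge3$ its $l$th cumulant is $-\psi_j^{(l)}(t)$. A log-concave law of variance at most $1$ has $l$th central absolute moment at most $(Cl)^l$, with $C\ge1$ absolute. The formula expressing cumulants through moments therefore gives $|\psi_j^{(l)}|\le(Cl)^{3l}$ for $l\ge2$.

Finally, $0\le\psi_j(0)\le O(H^2)$. Since $\psi_j\ge0$ and $\psi_j''\le1$, we also have $\psi_j'(0)^2\le2\psi_j(0)$. Theorem \ref{th:ridge} now applies with $c=3$ and $\theta=O(\kappa+\ln(mH/\epsilon))$. The matrix square root and the one-dimensional Gaussian integrals are computed to the required precision by standard methods.
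\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:design}}\label{ap:design}

\begin{proof}
Let $d$ be the dimension of the noise space and let $s$ be a power of $4$. Evaluating polynomials over a finite field of characteristic $2$ gives an explicit sample space of size $(ds)^{O(k)}$ that carries $ds$ uniform signs, any $2k$ of which are independent \cite{ABI}. Let each coordinate of the noise be $s^{-1/2}$ times the sum of its own $s$ signs.

Moments of degree at most $2k$ are then the same as for fully independent signs. Counting pairings shows that they differ from the Gaussian moments by at most $(2k)^{O(k)}/s$. By Hermite expansion, the absolute values of the monomial coefficients of a polynomial $p$ of degree at most $k$ sum to at most $(2dk)^{O(k)}\|p\|$. Hence some $s=(2dk)^{O(k)}/\tau$ gives a $(k,\tau)$-design. Its size and the norms of its points are moderate.
\end{proof}

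\section{Proof of Corollary \ref{cor:lp}}\label{ap:lp}

\begin{proof}
We follow Indyk's derandomization of stable embeddings \cite{In}. Assume $\alpha>1$, and put $\epsilon'=c\epsilon/n$ for a small constant $c$. Let $S_1,\dots,S_m$ be independent symmetric $\alpha$-stable variables with $\E|S_i|=1$. Then $\E|\sum_iS_iy_i|=\|y\|_\alpha$.

Each $S_i$ has a finite moment of some order greater than $1$. Truncating and discretizing its quantile function therefore gives a rational variable $S_i'$ with $\E|S_i-S_i'|\le\epsilon'/m$. This variable is bounded by $(m/\epsilon')^{O(1)}$ and is an explicit function of $O(\ln(m/\epsilon'))$ random bits.

Fix $y$ with $\|y\|_\alpha=1$. A read-once branching program of width $(m/\epsilon')^{O(1)}$ computes $\sum_iS_i'y_i$ to within $\epsilon'$. Nisan's generator \cite{Ni}, with seed length $O(\ln^2(m/\epsilon'))$, preserves the law of the final state of every such program up to any prescribed inverse polynomial error in total variation.

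Let $S$ be the matrix whose rows are the vectors $(S_1',\dots,S_m')$ produced by the seeds, divided by the number of seeds. Then $\|Sy\|_1=(1+O(\epsilon'))\|y\|_\alpha$ for all $y$. Consequently, the desired volume is $(1+O(\epsilon'))^n\vol K(SA)$. The matrix $SA$ has $\exp(O(\ln^2(m/\epsilon')))$ rows, and Theorem \ref{th:main} completes the proof.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ABI} N. Alon, L. Babai and A. Itai. A fast and simple randomized parallel algorithm for the maximal independent set problem. \emph{J. Algorithms} 7 (1986).

\bibitem{BG} A. Bandyopadhyay and D. Gamarnik. Counting without sampling: asymptotics of the log-partition function for certain statistical physics models. \emph{Random Structures Algorithms} 33 (2008).

\bibitem{BF} I. B\'ar\'any and Z. F\"uredi. Computing the volume is difficult. \emph{Discrete Comput. Geom.} 2 (1987).

\bibitem{Ba} A. Barvinok. Computing Gaussian and exponential integrals in $\R^n$. arXiv:2606.23556.

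\bibitem{BaR} A. Barvinok and M. Rudelson. A quick estimate for the volume of a polyhedron. arXiv:2112.06322.

\bibitem{BeR} F. Bencs and G. Regts. Approximating the volume of a truncated relaxation of the independence polytope. arXiv:2404.08577.

\bibitem{DK} A. Dalalyan and A. Karagulyan. User-friendly guarantees for the Langevin Monte Carlo with inaccurate gradient. \emph{Stochastic Process. Appl.} 129 (2019).

\bibitem{DF} M. Dyer and A. Frieze. On the complexity of computing the volume of a polyhedron. \emph{SIAM J. Comput.} 17 (1988).

\bibitem{DFK} M. Dyer, A. Frieze and R. Kannan. A random polynomial-time algorithm for approximating the volume of convex bodies. \emph{J. ACM} 38 (1991).

\bibitem{ENT} A. Eskenazis, P. Nayar and T. Tkocz. Gaussian mixtures: entropy and geometric inequalities. \emph{Ann. Probab.} 46 (2018).

\bibitem{FGWWY} W. Feng, H. Guo, C. Wang, J. Wang and Y. Yin. Towards derandomising Markov chain Monte Carlo. \emph{Proc. FOCS} (2023).

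\bibitem{GR} D. Gamarnik and K. Ramanan. Uniqueness of Gibbs measures for continuous hardcore models. \emph{Ann. Probab.} 47 (2019).

\bibitem{GS} D. Gamarnik and D. Smedira. Computing the volume of a restricted independent set polytope deterministically. arXiv:2312.03906.

\bibitem{GN} H. Guo and Vishvajeet N. Deterministic approximation for the volume of the truncated fractional matching polytope. arXiv:2409.07283.

\bibitem{In} P. Indyk. Stable distributions, pseudorandom generators, embeddings, and data stream computation. \emph{J. ACM} 53 (2006).

\bibitem{Ja} S. Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

\bibitem{Ka} D. Kane. $k$-independent Gaussians fool polynomial threshold functions. \emph{Proc. CCC} (2011).

\bibitem{KNW} D. Kane, J. Nelson and D. Woodruff. On the exact space complexity of sketching and streaming small norms. \emph{Proc. SODA} (2010).

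\bibitem{LV} T. Lyons and N. Victoir. Cubature on Wiener space. \emph{Proc. R. Soc. Lond. A} 460 (2004).

\bibitem{NS} H. Narayanan and P. Srivastava. Deterministically approximating the volume of a Kostka polytope. arXiv:2503.06459.

\bibitem{NT} P. Nayar and T. Tkocz. On a convexity property of sections of the cross-polytope. \emph{Proc. Amer. Math. Soc.} 148 (2020).

\bibitem{Ni} N. Nisan. Pseudorandom generators for space-bounded computation. \emph{Combinatorica} 12 (1992).

\bibitem{We} D. Weitz. Counting independent sets up to the tree threshold. \emph{Proc. STOC} (2006).

\bibitem{YZ} Y. Yin and X. Zhang. Deterministic approximate counting beyond bounded degree. arXiv:2611.41741.

\end{thebibliography}

\end{document}
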